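\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Sm}{\mathcal S}
\newcommand{\Pp}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\nrm}[1]{\Vert#1\Vert}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title{Vortex stretching in single-signed axi-symmetric flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the vorticity of an axi-symmetric Euler flow without swirl can grow without bound even when it has a single sign. For a generic non-negative datum with finite circulation and velocity in $H^\infty(\R^3)$, the vorticity maximum exceeds a positive power of time along a sequence of times tending to infinity. For finite impulse we find the optimal exponent: the maximum is always $O((t\log t)^{1/4})$, and generic non-negative $H^3$ perturbations of Hill's vortex attain the exponent $1/4$. Finally, a generic vortex patch of finite volume inside a cylinder leaves every cylinder. Our data are not compactly supported.
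\end{abstract}

\section{Introduction}

\subsection{Axi-symmetric Euler equations and the sign of the vorticity}

In cylindrical coordinates, an incompressible flow in $\R^3$ that is axi-symmetric without swirl has vorticity $\omega=r\xi(r,z)e_\theta$. The Euler equations for such flows read
\begin{equation}\label{euler}
\partial_t\xi+u\cdot\nabla\xi=0,\qquad u=\K[\xi]:=\nabla\times(-\Delta)^{-1}(r\xi e_\theta).
\end{equation}
Since $\xi$ is transported, the vorticity grows only when fluid particles move away from the axis. We consider \emph{single-signed} flows, $\xi\ge0$. The basic example is Hill's vortex $\xi_H$, the indicator function of the unit ball, which travels along the axis with speed $W_H=2/15$.

The sign works against stretching, because the conserved impulse
\[
I[\xi]=\frac12\int_{\R^3}r^2\xi\,dx
\]
limits the amount of vorticity far from the axis. Choi and Jeong \cite[Corollary 1.3]{CJ} showed that the flow at the front of Hill's vortex can still amplify the vorticity maximum by any prescribed factor in finite time, with a datum that depends on the factor. To our knowledge, it has remained open whether one single-signed solution with bounded $\xi$ can have unbounded vorticity. We show that this is the generic behavior.

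\subsection{Main results}

A datum $\xi_0$ is called \emph{admissible} if it is axi-symmetric and
\[
\xi_0\ge0,\qquad \xi_0\in L^1\cap L^\infty,\qquad r\xi_0\in L^2\cap L^\infty .
\]
Admissible data have unique global solutions, and these stay in $H^\infty=\bigcap_kH^k$ if the initial velocity belongs to $H^\infty$ \cite{UY,SY,Dan}. We use two complete metric spaces of admissible data:
\begin{align*}
\Y&:\quad\text{those for which } \nrm{\xi_0}_{L^1}+\nrm{\K[\xi_0]}_{H^k}\text{ is finite for every }k,\\
\X&:\quad\text{those for which } \nrm{(1+r^2)\xi_0}_{L^1}+\nrm{\xi_0}_{L^\infty}+\nrm{\K[\xi_0]}_{H^3}\text{ is finite},
\end{align*}
with the topologies given by these norms. A property is \emph{generic} if it holds on a dense $G_\delta$ set.

\begin{mainthm}[Smooth solutions]\label{thmA}
For generic $\xi_0\in\Y$, the global smooth solution of \eqref{euler} satisfies
\begin{equation}\label{growthA}
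\limsup_{t\to\infty}\,t^{-1/100}\nrm{\omega(t)}_{L^\infty}=\infty .
\end{equation}
More generally, for any admissible $\xi_b$, such as $\xi_H$, and generic $\xi_0\in\Y$, the solution with datum $\xi_b+\xi_0$ satisfies \eqref{growthA}.
\end{mainthm}

For data of finite impulse we determine the optimal exponent.

\begin{mainthm}[The optimal rate]\label{thmB}
Let $\xi_b$ be admissible with $I[\xi_b]<\infty$.
\begin{enumerate}[label=\textup{(\Roman*)}]
\item The solution with datum $\xi_b$ satisfies
\[
\nrm{\omega(t)}_{L^\infty}\le 2\nrm{\omega(0)}_{L^\infty}+C\big(t\log(2+t)\big)^{1/4},\qquad t\ge0,
\]
where $C$ depends only on $I[\xi_b]$ and $\nrm{\xi_b}_{L^\infty}$.
\item For generic $\xi_0\in\X$, the solution with datum $\xi_b+\xi_0$ satisfies
\[
\limsup_{t\to\infty}\,t^{-1/4}(\log t)^{1/2}\nrm{\omega(t)}_{L^\infty}=\infty .
\]
\end{enumerate}
\end{mainthm}

Small elements of $\X$ are covered by Choi's stability theorem \cite[Theorem 1.2]{Choi}. Taking $\xi_b=\xi_H$ therefore gives an infinite-time version of \cite[Corollary 1.3]{CJ}.

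\begin{corollary}[Stretching near Hill's vortex]
For every $\eps>0$ there is $\xi_0\in\X$, of norm less than $\eps$, such that the solution with datum $\xi_H+\xi_0$ stays $\eps$-close to a translate of $\xi_H$ in $L^2\cap L^1((1+r^2)dx)$ for all $t\ge0$, while
\[
\limsup_{t\to\infty}\frac{\log\nrm{\omega(t)}_{L^\infty}}{\log t}=\frac14 .
\]
\end{corollary}

The proofs of Theorems \ref{thmA} and \ref{thmB} use weak vorticity that starts far from the axis. The last result shows that unbounded growth is possible without it.

\begin{mainthm}[Escape from a cylinder]\label{thmC}
Consider the axi-symmetric sets $\Omega\subset\{r\le1\}$ of finite volume, with the metric $|\Omega\triangle\Omega'|$. For generic $\Omega$, the solution with datum $\mathbf 1_\Omega$ satisfies $\sup_{t\ge0}\nrm{\omega(t)}_{L^\infty}=\infty$. Moreover, for a generic element of $\{\xi_0\in\Y:\supp\xi_0\subset\{r\le1\}\}$, no cylinder $\{r\le\rho\}$ contains $\supp\xi(t)$ for all $t\ge 0$.
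\end{mainthm}

\begin{remark}[What is not proved]
Our data are not compactly supported, and the problem remains open for compactly supported data. In Theorem \ref{thmA} the energy and the circulation are finite, but we do not obtain finite impulse, and the exponent $1/100$ is not optimal. When $\xi_b=\xi_H$, the vorticity whose growth we detect belongs to the perturbation and not to the spherical core.
\end{remark}

\subsection{Related works}

\noindent\textbf{Vorticity of both signs.} Childress \cite{Chi} predicted that the maximal growth rate without swirl is $t^{4/3}$. The upper bound was proved by Lim--Jeong \cite{LJ} and extended in \cite{SWZ,EY}. Lower bounds were obtained in \cite{CJ2,GMT,EY,CFQ}, and del Pino--Juneman--Musso--Wei \cite{DJMW} recently constructed patches attaining $t^{4/3}$. All these lower bounds concern vorticity that is odd in $z$, so that two rings of opposite signs drive each other outward. This mechanism is absent when $\xi\ge0$.

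\medskip
\noindent\textbf{Confinement.} For compactly supported $\xi_0\ge0$, Maffei--Marchioro \cite{MM} proved that the support stays in $\{r\le Ct^{1/4}\log t\}$ for large $t$, following the planar results \cite{Mar,ISG}. A bound of order $(t\log t)^{1/2}$ for backward motion along the axis is recalled in \cite[Section 1.3]{CJ}. These arguments use that the distant region is initially free of vorticity. Proposition \ref{barrier} keeps their symmetrization of the Biot--Savart kernel, but applies to every trajectory with no assumption on the support.

\medskip
\noindent\textbf{Stability and filamentation.} We rely on Choi's analysis \cite{Choi} of the variational problem of Friedman--Turkington \cite{FT}. That stable vortices leave long tails was proved in \cite{CJ} for Hill's vortex and by Guo--Jeong--Zhao \cite{GJZ} for thin rings. The example behind Theorem \ref{thmB}(II) is a rescaling, with control of the norms, of the one in \cite[Corollary 1.3]{CJ}. The same front flow is used for ill-posedness in \cite{CX}. Combining finite-time examples by placing them far apart is a standard device \cite{BL}, as is the use of Baire's theorem for growth problems \cite{AS}.

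\subsection{Ideas of the proof}

\begin{itemize}
\item \textbf{The obstacle for smooth data.} A Hill vortex of radius $R$ lifts the fluid that it overtakes to radius $R$. If its energy is bounded, its speed is at most of order $R^{-3/2}$. A smooth bump of height $\theta$ moves by itself with speed roughly $\theta$. So the large vortex catches the bump only when $\theta R\ll1$, and no growth results. A tiny, slow bump avoids this obstacle, but is small only in low Sobolev norms. This is why $H^3$ appears in Theorem \ref{thmB}.

\item \textbf{A sack of irrotational fluid (Theorem \ref{thmA}).} We join the core of a thin ring to the axis by an arc on which $\xi\ge1$. As the ring advances, fluid passes through its hole and is caught under the arc, as in a sack. This fluid is left almost at rest, so a very slow large vortex can overtake it. If the vorticity stayed bounded, the arc, and hence the trapped fluid, would stay in a thin cylinder. We show that this fluid can then neither pass through the large vortex, nor stay ahead of it, nor fit inside it. We never need to know the shape of the tail. The topological step is in the spirit of \cite{DEJ}, and the estimate on the tail is a monotonicity formula in the spirit of \cite{MaMe}.

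\item \textbf{A moving barrier (Theorem \ref{thmB}).} We move a cylinder outward slightly faster than the fluid near it. It can move fast only by overtaking vorticity, and the impulse limits how much there is to overtake.

\item \textbf{Nested vortices (Theorem \ref{thmC}).} A fast Hill vortex arriving from behind pushes the surrounding fluid outward, as a solid sphere does \cite{Dar}. These displacements add up when many vortices of very different speeds arrive at once.
\end{itemize}

\subsection{Organization of the paper}
Section 2 collects kernel estimates, a gluing lemma and facts on stable rings. Theorems \ref{thmB}, \ref{thmA} and \ref{thmC} are proved in Sections 3, 4 and 5, respectively.

\section{Preliminaries}

We identify axi-symmetric functions and sets with those on $\Pi=\{(r,z):r\ge0\}$. For $x=(r,z)$ and $x'=(r',z')$, the distance $|x-x'|$ is measured in $\Pi$. Integrals, norms $\nrm{\cdot}_p$ and volumes refer to the measure $dx=2\pi r\,dr\,dz$ of $\R^3$.

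\subsection{The Biot--Savart kernel}

The stream function is $\psi(x)=\int G(x,x')\xi(x')\,dx'$, where
\[
G(x,x')=\frac{\sqrt{rr'}}{4\pi^2}F\Big(\frac{|x-x'|^2}{rr'}\Big),\qquad F(s)=\int_0^\pi\frac{\cos\vartheta\,d\vartheta}{\sqrt{2-2\cos\vartheta+s}} .
\]
The function $F$ is positive and decreasing, with $F(s)\sim\frac12\log\frac1s$ as $s\to0$ and $F(s)\sim\frac\pi2s^{-3/2}$ as $s\to\infty$ \cite{FS}. The velocity $u=\K[\xi]$ has the kernel $K=(K^r,K^z)=r^{-1}(-\partial_zG,\partial_rG)$, and the energy is $E[\xi]=\frac12\int|u|^2=\frac12\int\psi\xi$. For $\xi$ of any sign, \cite{FS} and \cite{Dan} give
\begin{equation}\label{vel}
\nrm{u}_\infty\le C\nrm{r^2\xi}_1^{1/4}\nrm{\xi}_1^{1/4}\nrm{\xi}_\infty^{1/2},\qquad
\nrm{u^r/r}_\infty\le C\nrm{\xi}_1^{1/3}\nrm{\xi}_\infty^{2/3}.
\end{equation}
The velocity $u_H=\K[\xi_H]$ of Hill's vortex is Lipschitz and $|u_H|\le1/3$. With $\varrho^2=r^2+z^2$,
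\begin{equation}\label{hill}
(u_H^r,\,u_H^z-W_H)=\begin{cases}\frac32W_H\,(rz,\ 1-z^2-2r^2),&\varrho\le1,\\[2pt]
W_H\big(\frac32rz\varrho^{-5},\ \varrho^{-3}-\frac32r^2\varrho^{-5}-1\big),&\varrho>1.\end{cases}
\end{equation}

\begin{lemma}\label{kernel}
The following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $|K(x,x')|\le C\min\{|x-x'|^{-1},\,r'^2|x-x'|^{-3}\}$ and $|K^r(x,x')|\le Crr'^2|z-z'|^{-4}$.
\item $rK^r(x,x')=-r'K^r(x',x)$.
\item $K^z(x,x')\ge0$ if $r\le r'$ or $|z-z'|\ge2r$.
\item $K^z(x,x')+K^z(x',x)\ge c\,(r^2+r'^2)(r+r'+|z-z'|)^{-3}$.
\item $\int_{\{r\le M\}}|K(x,x')|\,dx\le CM^2$ for all $x'$ and $M>0$.
\item If $0\le\xi\le1$ and $\int\xi\le2$, then $\psi\le Cr\log(2+r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Up to a positive constant, $K(\cdot,x')$ is the Biot--Savart field of the circle through $x'$. Let $X\in\R^3$ be a point with coordinates $x$, and let $Y$ be the variable of integration. The line integral over the circle gives
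\[
|K|\le C\oint|X-Y|^{-2}\le\frac C{|x-x'|},\qquad K^z=c\oint\frac{r'-r\cos\vartheta}{|X-Y|^3},
\]
so $K^z\ge0$ for $r\le r'$. Off the disc spanned by the circle, $K$ is also the field of a uniform layer of dipoles on that disc. Hence $|\nabla^jK|\le Cr'^2\operatorname{dist}(X,\text{disc})^{-3-j}$ for $j=0,1$, and
\[
K^z=c\int_{\text{disc}}\frac{3(z-z')^2-|X-Y|^2}{|X-Y|^5}\,dS(Y).
\]
Since $K^r=0$ on the axis, (a) and (c) follow. Part (b) holds because $G$ is symmetric and depends on $z,z'$ only through $(z-z')^2$.

For $s=|x-x'|^2/(rr')$ we compute
\[
\frac{\partial_rs}r+\frac{\partial_{r'}s}{r'}=-\frac{2(r-r')^2}{(rr')^2}-s\,(r^{-2}+r'^{-2})\le0 .
\]
As $F'\le0$, the sum in (d) is at least $c\sqrt{rr'}(r^{-2}+r'^{-2})F(s)$. Now use $F(s)\ge c(4+s)^{-3/2}$.

By (a), $\int_\R|K|\,dz\le C\log(2+r'/|r-r'|)$. Integrating against $r\,dr$ gives (e). Finally, the asymptotics of $F$, applied separately for $r'\le2r$ and $r'>2r$, give $G\le Cr\log(2+r/|x-x'|)$. Splitting the integral for $\psi$ at $|x-x'|=(1+r)^{-1}$ gives (f).
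\end{proof}

\subsection{Components, continuity and gluing}

An admissible solution is transported by a volume-preserving flow of homeomorphisms that leaves the axis invariant. Its impulse and energy are conserved when finite. If $\xi_0=\eta_0+\zeta_0$ with $\eta_0,\zeta_0\ge0$, we let $\eta(t),\zeta(t)$ be the two parts transported by the flow of $\xi$. We call them \emph{components} of $\xi$, and write $u_\eta=\K[\eta]$ and $u_\zeta=\K[\zeta]$.

\begin{lemma}\label{cont}
Let $\eta^n$ be components of admissible solutions $\xi^n$. Assume that $\nrm{\eta^n}_{L^1\cap L^\infty}+\nrm{r\eta^n}_{L^2\cap L^\infty}$ is bounded on $[0,T]$, and that $\K[\xi^n-\eta^n]\to0$ uniformly on $\supp\eta^n(t)$, $t\le T$. If $\eta^n(0)\to\eta_0$ in distributions, then for each $t\le T$, $\eta^n(t)$ converges in distributions to the solution of \eqref{euler} with datum $\eta_0$.
\end{lemma}

\begin{proof}
The fields $\K[\eta^n]$ are bounded, so the transport equation makes $\eta^n$ equicontinuous in time with values in distributions. Along a subsequence, $\eta^n(t)$ converges weakly-$*$ for every $t$. The bound on $r\eta^n$ then gives locally uniform convergence of $\K[\eta^n]$. The limit solves \eqref{euler} and lies in the uniqueness class of \cite{Dan}.
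\end{proof}

When $\eta^n=\xi^n$, the second inequality in \eqref{vel} shows that it suffices to have the bound at $t=0$. In particular, $\nrm{\omega(t)}_\infty$ is lower semicontinuous under bounded weak convergence of the data.

\begin{lemma}[Gluing]\label{glue}
Let $\mathcal C$ be $\X$ or $\Y$, and let $f>0$ be non-decreasing on $[0,\infty)$. Suppose that there are data $\xi_0^n\to0$ in $\mathcal C$ with $\sup_t\nrm{\omega^n(t)}_\infty/f(t)\to\infty$. Then for every admissible $\xi_b$ and generic $\xi_0\in\mathcal C$, the solution with datum $\xi_b+\xi_0$ satisfies $\limsup_{t\to\infty}\nrm{\omega(t)}_\infty/f(t)=\infty$.
\end{lemma}

\begin{proof}
Let $O_k$ be the set of $\xi_0\in\mathcal C$ for which $\nrm{\omega(t)}_\infty>kf(t)$ at some time. It is open by lower semicontinuity. Given $\xi_0$, choose $n$ so that $\xi^n_0$ is small and its solution exceeds $kf$ at some time. As $D\to\infty$,
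\[
(\xi_b+\xi_0)(\cdot+De_z)+\xi_0^n\to\xi_0^n\quad\text{in distributions}.
\]
So $\xi_0+\xi^n_0(\cdot-De_z)\in O_k$ for large $D$, and $O_k$ is dense. Baire's theorem finishes the proof, since $\nrm{\omega(t)}_\infty$ is bounded on bounded time intervals.
\end{proof}

\subsection{Stable vortex rings}

For $\mu,\nu>0$, let $\Sm_{\mu,\nu}$ be the set of maximizers of $E$ among indicator functions $\xi$ of axi-symmetric sets with $I[\xi]=\mu$ and $\int\xi\le\nu$. We use the following results of \cite{Choi}; see Theorems 3.1, 3.2 and 5.1 there, and the outline in its Section 1.3.

\begin{theorem}[Choi]\label{choi}
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\Sm_{\mu,\nu}$ is not empty. Each $\bar\xi\in\Sm_{\mu,\nu}$ has compact support and equals $\mathbf 1_{\{\psi-Wr^2/2-\gamma>0\}}$ for some $W>0$ and $\gamma\ge0$. Thus it travels with speed $W$. If $\int\bar\xi<\nu$, then $\gamma=0$.
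\item Suppose $0\le\xi_n\le1$, $\limsup\int\xi_n\le\nu$, $\int\xi_n(1-\xi_n)\to0$, $I[\xi_n]\to\mu$, and $E[\xi_n]$ tends to the maximal energy. Then, after translations in $z$, a subsequence converges in $L^1(r^2dx)$ to an element of $\Sm_{\mu,\nu}$.
\item For $\mu=I[\xi_H]$ and large $\nu$, the set $\Sm_{\mu,\nu}$ consists of the translates of $\xi_H$.
\end{enumerate}
\end{theorem}

Define the \emph{center} of a non-zero function $0\le\xi\in L^1$ as the unique $\tau\in\R$ with $\int\tanh(z-\tau)\,\xi=0$. It depends continuously on $\xi\in L^1$. We say that $\xi$ is \emph{centered} if $\tau=0$. The next lemma says that a maximizer with large impulse outruns all the fluid near the axis. Identities like those in its proof go back to \cite{FT}.

\begin{lemma}\label{hollow}
There are $\mu,V,r_0,Z_0>0$ such that every centered $\bar\xi\in\Sm_{\mu,1}$ satisfies
\[
\int\bar\xi=1,\qquad W\ge4V,\qquad |\K[\bar\xi]|\le V\quad\text{on }\{r\le r_0\}\cup\{|z|\ge Z_0\}.
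\]
\end{lemma}

\begin{proof}
Let $\mu$ be large. Comparison with a round solid torus of volume $1$ gives $E:=E[\bar\xi]\ge c\sqrt\mu\log\mu$. Put $\Psi=\psi-Wr^2/2-\gamma$. Then $\int\bar\xi\,Y\cdot\nabla\Psi=-\int\bar\xi\,\Psi\operatorname{div}Y$ for smooth vector fields $Y$. Also $\int\bar\xi\,x\cdot\nabla\psi=E$, since $G$ is symmetric and homogeneous of degree one. The choices $Y=x$ and $Y=\frac12x-\frac32ze_z$ give
\[
3\gamma\int\bar\xi=7E-5W\mu,\qquad W\mu=\frac E2-\frac34\iint(z-z')\,\partial_zG\;\bar\xi(x)\bar\xi(x').
\]
By Lemma \ref{kernel}(a), the double integral is at most $C\int r\bar\xi\le C\sqrt\mu$ in absolute value. Hence $W\ge c\log\mu/\sqrt\mu$ and $\gamma\ge c\sqrt\mu\log\mu$. In particular $\int\bar\xi=1$.

On $\supp\bar\xi$ we have $\psi\ge\gamma$, so $r\ge c_1\sqrt\mu$ there by Lemma \ref{kernel}(f). Thus $|\K[\bar\xi]|\le C/\sqrt\mu=:V$ for $r\le r_0:=c_1\sqrt\mu/2$. Fix $\mu$ so large that $W\ge4V$. By Theorem \ref{choi}(ii), the centered maximizers form a compact subset of $L^1((1+r^2)dx)$. By \eqref{vel}, their velocities form a compact set of continuous fields vanishing at infinity. This gives $Z_0$.
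\end{proof}

We also need a version of the speed estimate \cite[Theorem B]{CJ} for one component of a solution.

\begin{lemma}\label{track}
Let $\Sm$ be the set of translates of $\xi_H$, or the set $\Sm_{\mu,1}$ of Lemma \ref{hollow}, and let $\bar\xi\in\Sm$. For each $\eps>0$ there is $\delta>0$ with the following property. Let $\xi=\zeta+\eta$ be an admissible solution such that $0\le\zeta\le1$, $\nrm{\zeta(0)-\bar\xi}_1\le\delta$ and
\[
\big|E[\zeta]-E[\bar\xi]\big|+\big|I[\zeta]-I[\bar\xi]\big|+\int|u_\eta|\,\zeta\le\delta\quad\text{on }[0,T].
\]
Then the center $\tau(t)$ of $\zeta(t)$ is $C^1$. For each $t\le T$ there is a centered $\bar\xi_t\in\Sm$, with speed $W_t$, such that $v=u_\zeta(t,\cdot+\tau(t)e_z)-\K[\bar\xi_t]$ satisfies
\[
|\dot\tau(t)-W_t|+\nrm{v}_\infty+\nrm{v^r/r}_\infty\le\eps .
\]
The number $\delta$ does not depend on $T$, and is the same for all translates of $\bar\xi$.
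\end{lemma}

\begin{proof}
Differentiating the definition of the center gives
\begin{equation}\label{center}
\dot\tau\int\cosh^{-2}(z-\tau)\,\zeta=\int\cosh^{-2}(z-\tau)\,(u_\zeta^z+u_\eta^z)\,\zeta .
\end{equation}
Suppose the conclusion fails for states $\zeta_n=\zeta_n(t_n)$ with $\delta_n\to0$. The integrals $\int\zeta$ and $\int\zeta(1-\zeta)$ are conserved, so Theorem \ref{choi}(ii) applies. After translation, a subsequence converges in $L^1(r^2dx)$ to an element of $\Sm$. All elements of $\Sm$ have the same mass, so it converges in $L^1$ too. We may therefore take $\zeta_n$ and the limit to be centered. By \eqref{vel}, $v$ and $v^r/r$ tend to zero uniformly. For the limiting traveling wave, \eqref{center} holds with $u_\eta=0$ and $\dot\tau=W$. Hence $\dot\tau_n(t_n)\to W$, a contradiction.
\end{proof}

\section{Speed of fluid particles}

\subsection{Barrier estimates}

\begin{proposition}\label{barrier}
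Let $X=(X^r,X^z)$ be a trajectory of an admissible solution with finite impulse.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Suppose $\nrm{\xi}_\infty\le\Lambda$ and $I[\xi]\le J$. If $X^r$ goes from $\rho$ to $2\rho$ in time $T$, then
\[
\rho^4\le CJT\log(2+\Lambda\rho^5/J).
\]
\item Suppose $\nrm{\xi}_1\le m$, and $\nrm{\omega}_\infty\le M$ on a time interval of length $T$. Then $X^z$ decreases on this interval by at most $C\sqrt{mT\log(2+MT)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let the time interval be $[0,T]$. In the two cases we set
\begin{align*}
\text{(i)}\quad&h=r,&&m=8J/\rho^2,&&\ell=\rho/4,&&\delta=\min\{\ell,J/(\Lambda\rho^4)\};\\
\text{(ii)}\quad&h=-z,&&m\text{ as given},&&\ell=\sqrt{mT},&&\delta=\min\{\ell,\ell/(MT)\}.
\end{align*}
In case (i), $m$ bounds the mass in $\{r\ge\rho/2\}$, and the variable $s$ below is restricted to $[\rho,2\rho]$. Put $v_0=m/\ell$ and
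\[
p(y)=(\delta^2+y^2)^{-1/2},\qquad q=(p-\ell^{-1})_+,\qquad b(t,s)=v_0+\int q(h-s)\,\xi(t).
\]
Then $q$ is supported in $[-\ell,\ell]$ and $p\le q+\ell^{-1}$. Since $1/p$ is $1$-Lipschitz,
\begin{equation}\label{pq}
|q(y)-q(y')|\le|y-y'|\,p(y)p(y').
\end{equation}
We claim that, for an absolute constant $C_1$,
\begin{equation}\label{claim}
|u|\le C_1b\quad\text{on }\{h=s\},\qquad \int q(h-s)\,(u\cdot\nabla h)\,\xi\le C_1b^2 .
\end{equation}
Below, $p,q$ are evaluated at $h(x)-s$, and $p_*,q_*$ at $h(x')-s$.

In case (ii), the vorticity within distance $\delta$ of a point of $\{h=s\}$ induces there a velocity of at most $CM\delta\le Cv_0$. The rest induces at most $C\int p\xi\le Cb$. For the second inequality we symmetrize. By Lemma \ref{kernel}(a),(d) and \eqref{pq},
\[
-qK^z(x,x')-q_*K^z(x',x)\le C\frac{|q-q_*|}{|x-x'|}\le Cpp_* ,
\]
and integration against $\xi(x)\xi(x')$ gives the claim.

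In case (i), the vorticity in $\{r<\rho/2\}$ induces a velocity of at most $CJ/\rho^3\le Cv_0$ on $\{r\ge3\rho/4\}$. This is acceptable in both inequalities, so we may discard it. The first inequality follows as before, since the near field is at most $C\Lambda\rho\delta\le Cv_0$. For $r,r'\ge\rho/2$, Lemma \ref{kernel}(a),(b) and \eqref{pq} give
\[
qK^r(x,x')+q_*K^r(x',x)=\Big(\frac qr-\frac{q_*}{r'}\Big)rK^r(x,x')\le C\Big(pp_*+\frac{q_*}\rho\Big).
\]
Integration gives $C(b^2+bm/\rho)\le Cb^2$. This proves \eqref{claim}.

Now solve $\dot s=2C_1b(t,s)$ with $s(0)=h(X(0))$. In case (i), stop when $s=2\rho$. The first inequality in \eqref{claim} gives $h(X(t))\le s(t)$. Let $Q(y)=\int_{-\infty}^yq$, so that $0\le Q\le C\log(2+\ell/\delta)$. The second inequality gives
\[
\frac d{dt}\int Q(h-s)\,\xi\le C_1b^2-2C_1b(b-v_0)\le-\frac{C_1}2b^2+2C_1v_0^2 .
\]
Hence $\int b^2\,dt\le Cm\log(2+\ell/\delta)+Cv_0^2T$. By the Cauchy--Schwarz inequality,
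\[
s(t)-s(0)\le C\sqrt{mT\log(2+\ell/\delta)}+Cv_0T .
\]
Substituting the parameters proves both statements.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}

\begin{proof}
(I) If $X^r(t)=2\rho\ge2X^r(0)$, then Proposition \ref{barrier}(i) gives $\rho^4\le Ct\log(2+\rho)$. Thus every trajectory satisfies
\[
X^r(t)\le2X^r(0)+C(t\log(2+t))^{1/4}.
\]
Multiplying by $\xi_b(X(0))$ gives the bound.

(II) Fix small constants $\eps,\kappa>0$. Take a radial $\zeta_0\in C_c^\infty$, $0\le\zeta_0\le1$, so close to $\xi_H$ that the hypotheses of Lemma \ref{track} on $\zeta(0)$, $E$ and $I$ hold with $\delta/2$. Take a radial $\varphi\in C_c^\infty$, $0\le\varphi\le1$, equal to $1$ on the unit ball. For large $B$, consider the solution $\xi=\zeta+\eta$ with
\[
\eta_0(x)=B\varphi\big(B(x-e_z)/\kappa\big).
\]
We have $\nrm\eta_1\le C\kappa^3B^{-2}$, $\nrm\eta_\infty\le B$, and the total impulse is bounded. So \eqref{vel} gives $\nrm{u}_\infty\le C$ and $\nrm{u_\eta^r/r}_\infty\le C\kappa$.

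On $[0,20\log B]$ the support of $\eta$ therefore stays in $\{r\le C\log B\}$. On this interval, as $B\to\infty$,
\[
I[\eta]\to0,\qquad\nrm{u_\eta}_\infty\to0,\qquad\nrm{u_\eta}_2\le C\nrm{r\eta}_{6/5}\to0 .
\]
By conservation of the total energy and impulse, Lemma \ref{track} applies to $\zeta$, with $\tau(0)=0$.

Consider the box $\{r\le\frac1{10},\ |z-\tau-1|\le\frac1{10}\}$. By \eqref{hill}, if $\eps$ and $\kappa$ are small, then $u^r\ge r/10$ in the box, and $u^z-\dot\tau$ points inward on the two faces $|z-\tau-1|=\frac1{10}$. The particle starting at $(r,z)=(\kappa/B,1)$ carries $\xi\ge B$, and reaches $r=\frac1{10}$ before time $20\log B$. At that moment $\nrm\omega_\infty\ge B/10$.

Now take $B=R^5$ and $\theta=(\log R)^{-1/10}$, and consider the solution
\[
\theta R^{-5}\,\xi(\theta R^{-4}t,\,x/R).
\]
Its datum is the sum of a vortex of radius comparable to $R$ with impulse $O(\theta)$, and a bump of height $\theta$ and radius comparable to $R^{-4}$ centered on the axis. The velocity of the bump is $O(\theta R^{-4(7/2-k)})$ in $\dot H^k$. Hence the datum is $O(\theta)$ in $\X$. The vorticity reaches $\theta R/10$ before time $100\,\theta^{-1}R^4\log R$.

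For $f(t)=(t+e^2)^{1/4}(\log(t+e^2))^{-1/2}$, the ratio in Lemma \ref{glue} is at least $c\,\theta^{5/4}(\log R)^{1/4}$. This tends to infinity with $R$, and the lemma applies.
\end{proof}

\section{Dynamics of smooth solutions}

\subsection{Fluid trapped under an arc}

The next lemma concerns an arc with one end on the axis. A particle that passes between the axis and the other end cannot get farther from the axis than the arc does.

\begin{lemma}\label{sack}
Let $\Gamma:[0,T]\times[0,1]\to\Pi$ and $P:[0,T]\to\Pi$ be continuous, with $P^r>0$, $\Gamma^r(t,0)=0$ and $P(t)\ne\Gamma(t,s)$ for all $t,s$. Write $X(t)=\Gamma(t,1)$. Assume that
\begin{enumerate}[label=\textup{(\alph*)}]
\item $P^z(0)>\Gamma^z(0,s)$ for all $s$;
\item $P^r(t)<X^r(t)$ whenever $P^z(t)=X^z(t)$;
\item $P^z(T)<X^z(T)$.
\end{enumerate}
Then $P^r(T)\le\max_s\Gamma^r(T,s)$.
\end{lemma}

\begin{proof}
Write $\Gamma-P=|\Gamma-P|(\cos\Theta\,e_z+\sin\Theta\,e_r)$, with $\Theta$ continuous on the rectangle and $\Theta(0,0)\in(-\pi,-\frac\pi2)$. On the side $s=0$ we have $\sin\Theta<0$, so $\Theta\in(-\pi,0)$. On the side $t=0$, (a) gives $\Theta\in(-\frac{3\pi}2,-\frac\pi2)$. On the side $s=1$, (b) shows that $\Theta$ never equals $-\frac\pi2$, so $\Theta<-\frac\pi2$.

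If the conclusion fails, then $\sin\Theta<0$ on the side $t=T$, so $\Theta\in(-\pi,0)$ there. Thus $\Theta(T,1)\in(-\pi,-\frac\pi2)$, which contradicts (c).
\end{proof}

\subsection{Norm inflation}

\begin{proposition}\label{inflation}
There are non-negative axi-symmetric $\eta_0,\zeta_*\in C_c^\infty(\R^3)$ such that, for all large $N$, the solution with datum
\[
\xi_0=\eta_0+\zeta_0,\qquad\zeta_0(x)=N^{-82}\zeta_*(x/N^{24}),
\]
satisfies $\nrm{\omega(t)}_\infty>N^3$ for some $t\le N^{82}$.
\end{proposition}

\begin{proof}
\textbf{Step 0: the data.} Take $\mu,V,r_0,Z_0$ from Lemma \ref{hollow} and fix $\bar\xi\in\Sm_{\mu,1}$. We shall apply Lemma \ref{track} to $\xi_H$ with $\eps=1/200$, and to $\bar\xi$ with $\eps=V/2$. Choose smooth compactly supported functions $\zeta_*,\eta_0$ with values in $[0,1]$, so close to $\xi_H$ and $\bar\xi$ respectively that the hypotheses on the $L^1$ distance, energy and impulse hold with $\delta/2$.

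We take $\zeta_*$ radial. We also arrange that $\eta_0=1$ on a path-connected set $U\subset\Pi$ that meets the axis, and that
\begin{equation}\label{U}
\int_{U^c}\eta_0\le\frac14,\qquad\frac34\le\int\eta_0\le2 .
\end{equation}
For this, exhaust $\{\bar\xi=1\}$ by finitely many squares, join them to each other and to the axis by thin strips, and mollify. Constants below may depend on these choices, but not on $N$. Set
\[
M=N^3,\qquad R=N^{24},\qquad w=N^{-34},\qquad L=N^{46},\qquad t_1=N^{49},\qquad T=N^{82}.
\]
Thus $\zeta_0=wR^{-2}\zeta_*(\cdot/R)$ is a vortex of radius about $R$ and speed about $W_Hw$. Its mass, energy and impulse are of order $wR=N^{-10}$, $w^2R^3=N^4$ and $wR^3=N^{38}$.

Assume, for a contradiction, that
\begin{equation}\label{H}
\nrm{\omega(t)}_\infty\le M\quad\text{on }[0,T].
\end{equation}

\medskip
\noindent\textbf{Step 1: the large vortex survives until time $T$.} Proposition \ref{barrier}(i), with $JT\le CN^{120}$, shows that $\supp\xi(t)\subset\{r\le N^{31}\}$ for $t\le T$. By \eqref{H} we have $r\eta\le M$, and the volume of $\supp\eta$ is constant. With Lemma \ref{kernel}(f), this gives
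\begin{equation}\label{small}
\int r\eta\le CM,\qquad I[\eta]\le CN^{34},\qquad E[\eta]\le CN^3\log N .
\end{equation}
The last two quantities are negligible compared with $I[\zeta_0]$ and $E[\zeta_0]$. By conservation of the total impulse and energy, and the triangle inequality in $L^2$,
\[
I[\zeta(t)]=(1+o(1))I[\zeta_0],\qquad E[\zeta(t)]=(1+o(1))E[\zeta_0]
\]
uniformly on $[0,T]$. Moreover,
\[
\frac{\int|u_\eta|\zeta}{w\int\zeta}\le\frac{C\nrm{u_\eta}_2}{wR^{3/2}}\le CN^{-1/2}(\log N)^{1/2}.
\]
So Lemma \ref{track} applies to $\zeta$ after rescaling lengths by $R$ and velocities by $w$. Let $\sigma(t)$ be the resulting center in the original variables, so that $\sigma(0)=0$, and put $y=z-\sigma(t)$. By \eqref{hill}, on $[0,T]$ we have $|u_\zeta|+|\dot\sigma|\le w$ and
\begin{equation}\label{large}
u_\zeta^z-\dot\sigma\ge\frac w{10}\quad\text{if } r,|y|\le\frac R4,\qquad\qquad
u_\zeta^z-\dot\sigma\le-\frac w{10}\quad\text{if } y\ge2R .
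\end{equation}

\medskip
\noindent\textbf{Step 2: the ring survives until time $2t_1$.} By \eqref{vel}, $\nrm{u_\zeta^r/r}_\infty\le Cw/R=CN^{-58}$. Lemma \ref{kernel}(b) gives $\frac d{dt}I[\eta]=\int ru_\zeta^r\eta$. Hence $I[\eta]=I[\eta_0]+o(1)$ on $[0,2t_1]$, and $\nrm{u_\eta}_\infty\le C$ there.

The field $u_\eta$ satisfies $\partial_tu_\eta+(\nabla\times u_\eta)\times(u_\eta+u_\zeta)=-\nabla p$ for some $p$. Therefore
\[
\Big|\frac d{dt}E[\eta]\Big|=\Big|\int u_\eta\cdot(u_\eta\cdot\nabla)u_\zeta\Big|\le C\nrm{\nabla u_\zeta}_{72}\,(1+E[\eta]).
\]
The Calder\'on--Zygmund inequality gives
\[
\nrm{\nabla u_\zeta}_{72}\le C\nrm{r\zeta}_{72}\le CN^{31}N^{-82}R^{3/72}=CN^{-50}.
\]
So $E[\eta]=E[\eta_0]+o(1)$ on $[0,2t_1]$. Since $|u_\zeta|\le w$, Lemma \ref{track} applies to $\eta$ on this interval.

Let $\tau(t)$ be the center of $\eta$, and put $d=z-\tau(t)$. Enlarge $Z_0\ge1$ so that $|d|<Z_0$ on $\supp\eta_0$. By Lemma \ref{hollow}, on $[0,2t_1]$,
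\begin{equation}\label{ring}
\dot\tau\ge V,\qquad u^z-\dot\tau\le-V\quad\text{on }\{r\le r_0\}\cup\{|d|\ge Z_0\}.
\end{equation}
In particular $\supp\eta\subset\{d\le Z_0\}$. By Lemma \ref{kernel}(a) and \eqref{vel},
\[
|u^r|/r\le C(1+d_+)^{-4}+CN^{-58}.
\]
While a particle is in $\{r\le r_0,\ d\ge-Z_0\}$, its coordinate $d$ decreases at rate at least $V$. So the right side has bounded time integral along it, and its radius grows by a factor of at most some $C_1\ge1$. Set $r_1=r_0/(2C_1)$ and $r_2=r_1/(2C_1)$. On $[0,2t_1]$ we obtain the following.
\begin{itemize}
\item[($*$)] A particle with radius $\rho\le r_1$ and $d\ge-Z_0$ keeps radius at most $C_1\rho$, and satisfies $\dot d\le-V$, until it reaches $d=-Z_0$. Any particle that reaches $d=-Z_0$ has $d<-Z_0$ afterwards.
\end{itemize}

\medskip
\noindent\textbf{Step 3: a tube of fluid is trapped.} Since $\int\tanh(d)\,\eta=0$ and $Z_0\ge1$, the mass of $\eta(2t_1)$ in $\{d>-Z_0\}$ exceeds $1/4$. By \eqref{U}, some trajectory $X$ starting in $U$ has $d>-Z_0$ at time $2t_1$. By ($*$),
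\begin{equation}\label{X1}
|X^z-\tau|\le Z_0,\qquad X^r>r_1\qquad\text{on }[0,t_1].
\end{equation}
Thus $X^z(t_1)\ge Vt_1-C$. By \eqref{H} and Proposition \ref{barrier}(ii), $X^z$ later decreases by at most $CN^{41}\log N$. Hence
\begin{equation}\label{X2}
X^z\ge Z:=Vt_1/2\qquad\text{on }[t_1,T].
\end{equation}
Join the axis to $X(0)$ by a path in $U$, and let $\Gamma(t,\cdot)$ be its image under the flow. On this arc $\xi\ge1$, so \eqref{H} gives $\Gamma^r\le M$.

Consider the trajectories $P$ that start in the tube
\[
\Pp=\{0<r<r_2,\ L<z<2L\},\qquad|\Pp|=cN^{46}.
\]
Let $T_P$ be the first time at which $P^z=Z$, with $T_P=T$ if there is no such time in $[0,T]$. We claim that
\begin{equation}\label{trap}
P^r(t)\le M\qquad\text{for }0\le t<T_P .
\end{equation}
By ($*$), $P^r<r_1$ until $P$ reaches $d=-Z_0$, and this happens before time $t_1$ because $L\ll t_1$. After that, $P^z<X^z$ for all $t<T_P$: we use ($*$) and \eqref{X1} up to time $t_1$, and \eqref{X2} afterwards. So whenever $P^z=X^z$ we have $P^r<r_1<X^r$. Also, $P$ starts ahead of the arc and never meets it, since the flow is injective. Thus \eqref{trap} holds directly before the passage, and by Lemma \ref{sack} after it.

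\medskip
\noindent\textbf{Step 4: $\eta$ is rarely in the middle of the large vortex.} Set
\[
g=(1-4|y|/R)_+,\qquad q=g^3,\qquad m(t)=\int q\,\eta .
\]
We first show that
\begin{equation}\label{self}
\int q\,u_\eta^z\,\eta\ge-CR^{-3}\Big(\int r\eta\Big)^2 .
\end{equation}
Let $r\ge r'$. Write $g_*,q_*$ for the values at $x'$, and put $k=K^z(x,x')$, $k_*=K^z(x',x)$. It suffices to prove that
\[
S:=qk+q_*k_*\ge-Cr'^2/R^3 .
\]
By Lemma \ref{kernel}(c),(d), we have $k_*\ge0$ and $k+k_*\ge0$. So $S\ge0$ if $k\ge0$ or $q\le q_*$.

In the remaining case $|z-z'|\le2r$ and $g>g_*$. Then $k+k_*\ge c/r$ and $q-q_*\le12g^2|z-z'|/R$. By Lemma \ref{kernel}(a), $|z-z'|\,|k|\le C(r'/r)^2$. Therefore
\[
S=q_*(k+k_*)+(q-q_*)k\ge\frac{cg_*^3}r-\frac{Cg^2}R\Big(\frac{r'}r\Big)^2 .
\]
If $g\ge C_2r/R$ with $C_2$ large, then $g_*\ge g-8r/R\ge g/2$ and $S\ge0$. Otherwise $S\ge-Cr'^2/R^3$. This proves \eqref{self}.

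Let $\chi(y)=R^{-1}\int_{-\infty}^yq$, so that $0\le\chi\le1$. By \eqref{small}, the mass of $\eta$ in $\{r\ge R/4\}$ is at most $CM/R$. Using \eqref{large} and \eqref{self},
\[
\frac d{dt}\int\chi(y)\,\eta=\frac1R\int q\,(u_\zeta^z-\dot\sigma+u_\eta^z)\,\eta\ge\frac w{10R}\Big(m-\frac{CM}R\Big)-\frac{CM^2}{R^4}.
\]
Integrating in time,
\begin{equation}\label{mor}
\int_0^T\Big(m(t)+\frac MR\Big)dt\le C\Big(\frac Rw+\frac{TM}R+\frac{TM^2}{wR^3}\Big)\le CN^{61}.
\end{equation}

\medskip
\noindent\textbf{Step 5: the trapped fluid has nowhere to go.} We have
\begin{equation}\label{cyl}
\int_{\{r\le M\}}|u_\eta|\le CM^2,\qquad\int_{\{r\le M,\ |y|\le R/8\}}|u_\eta|\le CM^2\Big(m(t)+\frac MR\Big).
\end{equation}
The first bound is Lemma \ref{kernel}(e). For the second, apply the same lemma to the part of $\eta$ in $\{|y|\le3R/16\}$, whose mass is at most $64m(t)$. For the other part, Lemma \ref{kernel}(a) gives $|K|\le Cr'/R^2$, so by \eqref{small} it induces a velocity of at most $CM/R^2$.

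Let $\Pp(t)$ be the set of positions $P(t)$ of those particles of $\Pp$ for which $t<T_P$. By \eqref{trap}, $\Pp(t)\subset\{r\le M\}$. Since the flow preserves volume, integrals over these particles are controlled by \eqref{cyl}. There are four possibilities for a particle.

\begin{enumerate}[label=(\alph*)]
\item \emph{It reaches $z=Z$.} Then $\int_0^{T_P}|u^z|\,dt\ge Z/2$ along its path. The volume of such particles is at most
\[
CZ^{-1}\big(|\Pp|\,wT+M^2T\big)\le CN^{45}.
\]

\item \emph{It reaches $y=-R/8$ before time $T_P$.} Then it crosses the slab $\{|y|\le R/8\}$ backward. In this slab $\dot y\ge-|u_\eta|$, by \eqref{large} and $M\le R/4$. So $\int_0^{T_P}\mathbf 1_{\{|y|\le R/8\}}|u_\eta|\,dt\ge R/4$ along its path. By \eqref{cyl} and \eqref{mor}, the volume of such particles is at most
\[
CR^{-1}M^2N^{61}=CN^{43}.
\]

\item \emph{It is in $\{y>2R\}$.} There $\dot y\le-w/10+|u_\eta|$. Differentiating $(y-2R)_+$, we see that the particle spends a time of at most $10w^{-1}\big(2L+\int_0^{T_P}|u_\eta|\,dt\big)$ in this region before $T_P$. Hence
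\[
\frac1T\int_0^T|\Pp(t)\cap\{y>2R\}|\,dt\le\frac C{wT}\big(|\Pp|\,L+M^2T\big)\le CN^{44}.
\]

\item \emph{It is in $\{-R/8\le y\le2R\}$.} The part of $\Pp(t)$ in this region has volume at most $CM^2R=CN^{30}$.
\end{enumerate}

Choose $t<T$ at which the volume in (c) is at most $CN^{44}$. Adding the four bounds gives $cN^{46}=|\Pp|\le CN^{45}$. This is false for large $N$, so \eqref{H} fails.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}

\begin{proof}
The datum of Proposition \ref{inflation} satisfies $\nrm{\xi_0}_1\le C$ and $\nrm{\K[\xi_0]}_{H^k}\le C_kN^2$ for every $k$. Put $a=N^{-21/10}$. Then $a\xi_0\to0$ in $\Y$ as $N\to\infty$. The corresponding solution is $a\xi(at,x)$, and its vorticity exceeds $N^{9/10}$ at a time $t\le N^{841/10}$. Since $9/10>841/1000$, Lemma \ref{glue} applies with $f(t)=(1+t)^{1/100}$.
\end{proof}

\section{Escape from a cylinder}

\subsection{Nested vortices}

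\begin{proposition}\label{nest}
For every $\rho>0$ there is a compactly supported admissible datum, vanishing for $r>1$, such that $\supp\xi(T)$ meets $\{r>\rho\}$ for some $T>0$.
\end{proposition}

\begin{proof}
Let $\rho_*\ge1$ be the supremum of $r$ over the supports of all such solutions at all positive times, and suppose that $\rho_*<\infty$. Take one such solution $\bar\eta$, with datum $\eta_0$, a time $T>0$, and a point $(\rho,z_*)\in\supp\bar\eta(T)$ with $\rho>0$. We shall prove that
\begin{equation}\label{gain}
\rho^2\le\rho_*^2-1/\rho_* .
\end{equation}
This is a contradiction when $\rho$ is close to $\rho_*$.

For large $A$, let $\xi=\eta+\zeta$ be the solution with datum $\eta_0+\zeta_0$, where
\[
\zeta_0=A\,\xi_H\big(\cdot-(z_*-AW_HT)e_z\big).
\]
It stays in $\{r\le\rho_*\}$. Hence $I[\eta]$, $E[\eta]$ and $\nrm{u_\eta}_\infty$ are bounded independently of $A$ and $t$. After dividing the solution by $A$ and rescaling time, Lemma \ref{track} applies to $\zeta$ with $\delta\to0$ as $A\to\infty$. So the center $\tau$ of $\zeta$ satisfies, uniformly in time and space,
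\begin{equation}\label{fast}
A^{-1}\dot\tau\to W_H,\qquad A^{-1}u(t,\cdot+\tau e_z)\to u_H .
\end{equation}
Put $d=z-\tau$. By \eqref{hill}, $\dot d\le-A/10$ along trajectories in $\{d\ge2\}$. Thus $\supp\zeta\subset\{d\le2\}$, and Lemma \ref{kernel}(a) gives $|u_\zeta|\le CAd^{-3}$ for $d\ge3$. Consequently, while a particle is in $\{d\ge D\}$ with $D\ge3$, the field $u_\zeta$ moves it by at most $CD^{-2}$ in total.

Fix a small $\eps>0$ and a large $D$. By the preceding bounds, the particles of $\eta$ stay in a bounded set up to time $T-\eps$. Since $\tau(t)=z_*+AW_H(t-T)+o(A)$, they satisfy $d\ge cA\eps$ during this time, and $u_\zeta\to0$ on them. Lemma \ref{cont} gives $\eta(T-\eps)\to\bar\eta(T-\eps)$.

Hence, for large $A$, some particle of $\supp\eta$ is within $C\eps$ of $(\rho,z_*)$ at time $T-\eps$. It reaches $d=D$ at time $T+o(1)$, at a radius $\rho'$ with
\[
|\rho'-\rho|\le C(\eps+D^{-2}).
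\]
From then on we use the time variable $At$ and the coordinates $(r,d)$. By \eqref{fast} and Gronwall's inequality, on bounded time intervals the particle is $o(1)$-close to the trajectory of the Lipschitz field $u_H-W_He_z$ that starts at $(\rho',D)$.

By \eqref{hill}, the quantity $r^2(1-(r^2+d^2)^{-3/2})$ is constant on this trajectory. It reaches $d=0$ in bounded time, at a radius $\tilde\rho>1$ with
\[
\tilde\rho^2-1/\tilde\rho\ge\rho'^2(1-D^{-3}).
\]
The particle stays in $\{r\le\rho_*\}$, so $\tilde\rho\le\rho_*+o(1)$. Letting $A\to\infty$, and then $\eps\to0$ and $D\to\infty$, proves \eqref{gain}.
\end{proof}

\subsection{Proof of Theorem \ref{thmC}}

\begin{proof}
Fix $\rho$, and take the datum $\xi_0$ of Proposition \ref{nest}. For $a>0$, the solution with datum $a\xi_0$ has positive mass in $\{r>\rho\}$ at time $T/a$. By Lemma \ref{cont}, this property is stable under bounded weak approximation of the datum.

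For small $a$, the function $a\xi_0$ is a weak limit of indicator functions of bounded axi-symmetric subsets of $\{r\le1\}$ whose volumes tend to $a\int\xi_0$. So there is a set $\Omega'\subset\{r\le1\}$ of arbitrarily small volume whose patch solution reaches $\{r>\rho\}$. Similarly, approximating $\xi_0$ first by smooth functions and then taking $a$ small, we find arbitrarily small elements of $\Y$ supported in $\{r\le1\}$ with the same property.

We now argue as in Lemma \ref{glue}, using $\Omega\cup(\Omega'+De_z)$ for patches. In each of the two complete metric spaces, the data whose solution has positive mass in $\{r>\rho\}$ at some time form an open dense set. We intersect these sets over $\rho\in\mathbb N$. For a patch, $|\omega|=r$ on the patch, so its vorticity is unbounded.
\end{proof}

\end{document}
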